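\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\FF{\mathbb{F}}
\newcommand\EE{\mathbb{E}}
\newcommand\OO{\mathcal{O}}
\newcommand\aaa{\mathfrak{a}}
\newcommand\ccc{\mathfrak{c}}
\newcommand\qq{\mathfrak{q}}
\newcommand\mm{\mathfrak{m}}
\newcommand\kk{\mathfrak{k}}
\newcommand\Norm{\mathrm{N}}
\newcommand\Pf{\mathrm{Pf}}
\newcommand\Ind{\mathrm{Ind}}
\newcommand\ord{\mathrm{ord}}
\newcommand\ve{\varepsilon}
\newcommand\ba{\mathbf{a}}
\newcommand\bb{\mathbf{b}}
\newcommand\bn{\mathbf{n}}
\newcommand\by{\mathbf{y}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title{On the roots of quartic congruences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\ZZ[X]$ be any irreducible polynomial of degree $4$. We prove that the Weyl sums for the roots of $f$ modulo $m$, summed over $m\leq x$, are $O(x^{1-\delta})$ for an absolute constant $\delta>0$. Hooley's bound from 1964 saves only a power of $\log x$. We deduce that the roots are equidistributed modulo products of two primes. Along the way, we prove a bilinear estimate that produces friable values of the index form of a quartic field on the Pl\"ucker quadric.
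\end{abstract}

\maketitle

\section{Introduction}
In \cite{Hoo64}, Hooley proved that the roots of an irreducible polynomial congruence of degree at least $2$ become equidistributed as the modulus varies. His bound for the Weyl sums saves a small power of a logarithm. For quadratic polynomials one can save a power of the length of the sum, and it is a long-standing problem to do the same in higher degree. We solve this problem in degree $4$, with no condition on the Galois group.

Let $f\in\ZZ[X]$ be irreducible over $\QQ$ and of degree $4$. Put $e(y)=\exp(2\pi iy)$. For $h=(h_1,h_2,h_3)\in\ZZ^3$, write $h(X)=h_1X+h_2X^2+h_3X^3$ and
$$
\rho_h(m)=\sum_{\substack{\nu\bmod m\\ f(\nu)\equiv 0\bmod m}}e\left(\frac{h(\nu)}{m}\right).
$$
The number of roots $\rho(m)=\rho_0(m)$ satisfies $\rho(m)\ll m^{\ve}$ and $\sum_{m\leq x}\rho(m)\asymp x$.

Earlier work on such sums is of three kinds. First, for quadratic polynomials, power savings were obtained by Hooley \cite{Hoo63} and improved by Bykovski\u{\i} \cite{Byk}, and prime moduli were treated by Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{Toth}. Second, the method of \cite{Hoo64} applies in every degree. Kowalski and Soundararajan \cite{KS} traced it to the Chinese Remainder Theorem and extended it to the joint distribution of the powers of a root; see also Zehavi \cite{Zeh}. Prime moduli are estimated trivially in this method, so its savings are logarithmic. Third, one can parametrize the roots by elements of a number field, as in Hooley \cite{Hoo78} and Welsh \cite{Welsh}. This leads to very short Kloosterman-type sums. In his work on the largest prime factor of $n^3+2$, Heath-Brown \cite{HB1} bounded these sums by the $q$-analogue of van der Corput's method, for a specially chosen family of elements for which the modulus factors well. Ermoshin \cite{Erm} extended this to all monic irreducible cubics, and Dartyge \cite{Dar}, de la Bret\`eche \cite{Bre}, and Dartyge and Maynard \cite{DM} to quartics with Galois group $V_4$, $C_4$ or $D_4$. These arguments discard all other elements, so they do not bound the full Weyl sum. We know of no published power saving for the full sum for any irreducible polynomial of degree greater than $2$. We prove

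\begin{theorem}\label{mainthm}
There is an absolute constant $\delta>0$ with the following property. Let $f\in\ZZ[X]$ be irreducible over $\QQ$ and of degree $4$. Then, for all $x\geq 2$, all $h\in\ZZ^3$ with $0<|h|\leq x^{\delta}$, and all integers $a$ and $1\leq d\leq x^{\delta}$, we have
$$
\sum_{\substack{m\leq x\\ m\equiv a\bmod d}}\rho_h(m)\ll_f x^{1-\delta}.
$$
\end{theorem}

By the Erd\H{o}s--Tur\'an--Koksma inequality, the points $(\nu/m,\nu^2/m,\nu^3/m)\in(\RR/\ZZ)^3$ with $m\leq x$ therefore have discrepancy $O_f(x^{-\delta/2})$. The uniformity of our estimates also lets us pass to a thin set of moduli.

\begin{theorem}\label{semiprime}
Let $f$ be as above, let $h\in\ZZ^3$ be non-zero, and let $p$ and $q$ denote primes. Then, for $x\geq 100$,
$$
\sum_{\substack{pq\leq x,\ p<q}}\rho_h(pq)\ll_{f,h}\frac{x\log\log\log x}{\log x}.
$$
\end{theorem}

The prime ideal theorem gives $\sum_{pq\leq x,\,p<q}\rho(pq)\sim x\log\log x/\log x$. Hence the roots of $f$ modulo products of two primes are equidistributed. Both theorems are unconditional. The constant $\delta$ is extremely small, and we do not reach prime moduli or degree $5$; see Appendix~\ref{limits}.

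The proof turns the Weyl sum into a sum of a function $F$ over a box in $\ZZ^4$. On a line, $F$ is essentially a product of periodic functions, with periods governed by the index form of the plane spanned by the line. If the index is friable, then repeated $q$-van der Corput differencing, as in \cite{GR} and \cite{HB1}, gives cancellation. Most planes do not have friable index, and we get around this by observing that \emph{the other planes are not needed}. The sum of an arbitrary bounded function over a typical plane is determined by its distribution in small boxes and progressions (Proposition~\ref{PropS}). It is therefore enough to find a well-distributed set of friable planes.

This is difficult because there are only about $Y^4$ planes of height $Y$, while the index has size $Y^6$. The index is a norm from an algebra of degree $6$, and the Pl\"ucker relation says that a certain trace from the cubic resolvent vanishes. Factoring the Pl\"ucker vector turns this relation into an equation $\ba\cdot\bb=0$ in $\ZZ^3\times\ZZ^3$, which we treat as a bilinear form by a second application of Proposition~\ref{PropS}. The use of Cauchy's inequality and the large sieve on this equation goes back to Heath-Brown's Type~II estimate for $x^3+2y^3$ \cite{HB2}, and our proof of Proposition~\ref{PropS} follows that idea.

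Implied constants may depend on $f$, on $\ve>0$, and on fixed sets and smooth functions. Exponents written as $O(1)$ are absolute. The main parameters in each argument are fixed powers of one large number $H$, and a quantity is \emph{negligible} if it is $O_A(H^{-A})$ for every $A$. We write $\EE$ for an average. A star on a sum over $u\bmod q$, with $u$ an integer or an integer vector, means $\gcd(u,q)=1$.

\section{Algebraic Description of the Roots}\label{Algebra}

\subsection{Preliminaries}
Let $K=\QQ(\vartheta)$ with $f(\vartheta)=0$, and let $\OO$ be its ring of integers. For $\alpha\in K$, let $\alpha_1,\dots,\alpha_4\in\overline{\QQ}$ be its images under the four embeddings. We fix embeddings of $\overline{\QQ}$ into $\CC$ and into each $\overline{\QQ}_p$. For $y\in\QQ_p$, let $e_p(y)=e(\{y\}_p)$, where $\{y\}_p$ is the $p$-adic fractional part. Thus $e(y)=\prod_pe_p(y)$ for $y\in\QQ$.

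Fix integral ideals representing the ideal classes of $K$. Let $B$ be a positive integer divisible by their norms and by the leading coefficient and the discriminant of $f$. For $\gcd(m,B)=1$, the congruence $\vartheta\equiv\nu\bmod\aaa$ gives a bijection between the roots $\nu$ modulo $m$ and the ideals $\aaa$ of norm $m$ with $\OO/\aaa$ cyclic. The last condition says that, for each $p$, at most one embedding of $K$ into $\overline{\QQ}_p$ takes $\aaa$ into the maximal ideal.

A \emph{datum} consists of one of our representatives $\ccc$, a positive multiple $d$ of $B$, an element $r\in K\setminus\QQ$ with $dr\in\OO$, and a function $\varphi$ on $\ccc/d\ccc$ with $|\varphi|\leq1$ that vanishes at $\alpha$ unless $\alpha\ccc^{-1}$ is prime to $d$. We write $|r|=\max_j|r_j|$. For $p\nmid d$ and non-zero $\alpha\in\ccc$, set
$$
F_p(\alpha)=
\begin{cases}
1&\text{if every }\alpha_j\text{ is a }p\text{-adic unit},\\
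e_p(r_i/\Norm\alpha)&\text{if }\alpha_i\text{ is the only non-unit},\\
0&\text{otherwise.}
\end{cases}
$$
In the second case the $i$th embedding takes values in $\QQ_p$, so the definition makes sense. Put
$$
F(\alpha)=\varphi(\alpha)\prod_{p\nmid d}F_p(\alpha).
$$
Then $F$ is supported on primitive vectors of the lattice $\ccc$. Suppose that $\alpha\ccc^{-1}$ corresponds to a root $\nu$ modulo $m$, with $\gcd(m,d)=1$, and that $d_0\mid d$. Since $|\Norm\alpha|=m\Norm\ccc$, we have
\begin{equation}\label{Fweyl}
\prod_{p\nmid d}F_p(\alpha)=e\left(\frac{\overline{d_0}\,h(\nu)}{m}\right)\qquad\text{if}\qquad r=\operatorname{sign}(\Norm\alpha)\,\frac{h(\vartheta)\Norm\ccc}{d_0}.
\end{equation}
Here and below a bar over an integer denotes its inverse modulo the denominator.

\subsection{Planes and the cubic resolvent}\label{resolvent}
A \emph{plane} in $\ZZ^n$ is a primitive sublattice $P$ of rank $2$, and $\det P$ is its covolume. Choose a basis of $\ccc$, and so identify $\ccc$ with $\ZZ^4$ and $V=\wedge^2\ccc$ with $\ZZ^6$. In these coordinates the Pl\"ucker form is $\Pf=X_{12}X_{34}-X_{13}X_{24}+X_{14}X_{23}$. Let $\mathcal{Q}$ be the set of primitive $\Delta\in V$ with $\Pf(\Delta)=0$. The map $\Delta\mapsto P_\Delta=\{\alpha\in\ccc:\alpha\wedge\Delta=0\}$ is two-to-one from $\mathcal{Q}$ onto the planes in $\ccc$, and $\det P_\Delta=|\Delta|$.

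We also use a second set of coordinates. For $\Delta=v\wedge\theta$, put $\Delta_{ij}=v_i\theta_j-v_j\theta_i$, and extend linearly. The \emph{index form} is
$$
\Ind(\Delta)=\prod_{i<j}\Delta_{ij}.
$$
For $\Delta\in V$, each $\Delta_{ij}$ is an algebraic integer and $\Ind(\Delta)^2\in\ZZ$.

Let $E_6$ be the algebra of Galois-equivariant families $(\lambda_{ij})$ of algebraic numbers indexed by the six unordered pairs in $\{1,2,3,4\}$. Let $E_3$ be the analogous algebra for the three partitions $ij|kl$ into two pairs. These are \'etale $\QQ$-algebras of degrees $6$ and $3$, and need not be fields. The algebra $E_6$ acts on $V\otimes\QQ$ by $(\lambda\Delta)_{ij}=\lambda_{ij}\Delta_{ij}$, with determinant $\Norm\lambda$, and $\Ind(\lambda\Delta)=\Norm\lambda\cdot\Ind(\Delta)$. Fix an integer $B_1\geq1$ such that $\lambda V\subset V$ for all integral $\lambda\equiv1\bmod B_1$.

Let $\mathfrak{d}$ be the determinant of the matrix of conjugates of our basis of $\ccc$. Define $\bn(\lambda),\by(\Delta)\in E_3$ by
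$$
\bn(\lambda)_{ij|kl}=\lambda_{ij}\lambda_{kl},\qquad \by(\Delta)_{ij|kl}=\operatorname{sign}(ijkl)\,\Delta_{ij}\Delta_{kl}/\mathfrak{d}.
$$
Then $\Pf(\Delta)=\operatorname{Tr}\by(\Delta)$ and $\by(\lambda\Delta)=\bn(\lambda)\by(\Delta)$. For integral $\lambda$, let $\ba(\lambda)\in\ZZ^3$ be the coordinate vector of $\bn(\lambda)$ in an integral basis of $E_3$. Let $\bb(\Delta)$ be the coordinate vector of $c_0\by(\Delta)$ in the dual basis, where the fixed integer $c_0\geq 1$ is chosen so that $\bb(V)\subset\ZZ^3$. We obtain
\begin{equation}\label{dot}
c_0\Pf(\lambda\Delta)=\ba(\lambda)\cdot\bb(\Delta).
\end{equation}
If $\Norm\lambda$ is squarefree, then $\ba(\lambda)$ is primitive, because $\bn(\lambda)$ has norm $\Norm\lambda$. Also, $\bb(\Delta)$ determines the products $\Delta_{ij}\Delta_{kl}$. The divisor bound and Dirichlet's unit theorem in the Galois closure of $K$ therefore give, for $X\geq 2$ and every $b$,
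\begin{equation}\label{fibres}
\#\{\Delta\in V:\ |\Delta|\leq X,\ \Ind(\Delta)\neq0,\ \bb(\Delta)=b\}\ll X^{\ve}.
\end{equation}

\subsection{Restriction to a line}
Let $v,\theta\in\ccc$, let $\Delta=v\wedge\theta$, and suppose that $\Ind(\Delta)\neq0$. Fix a non-zero integer $s$. For $t\in\ZZ$, put
$$
\alpha(t)=sv+t\theta,\qquad c_j=\frac{\theta_j^3}{s^3\prod_{k\neq j}\Delta_{kj}},\qquad G(t)=\sum_{j=1}^4\frac{r_jc_j}{\alpha_j(t)}\in\QQ,
$$
and let $\qq=d\,|s|\,\Ind(\Delta)^2$.

\begin{lemma}\label{line}
There are functions $\psi_p:\ZZ\to\CC$, with $|\psi_p|\leq1$ and with period $p^{3\ord_p\qq}$, such that
$$
F(\alpha(t))=\varphi(\alpha(t))\,e(G(t))\prod_{p\mid\qq}\psi_p(t).
$$
\end{lemma}
\begin{proof}
Write $\alpha=\alpha(t)$. We have $\alpha_k\theta_j-\alpha_j\theta_k=s\Delta_{kj}$. Apply the identity $\sum_jy_j^3/\prod_{k\neq j}(y_j-y_k)=1$ with $y_j=\theta_j/\alpha_j$. It gives $1/\Norm\alpha=\sum_jc_j/\alpha_j$, and hence, for each $i$,
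\begin{equation}\label{partial}
\frac{r_i}{\Norm\alpha}-G(t)=\sum_{j\neq i}\frac{(r_i-r_j)c_j}{\alpha_j}.
\end{equation}
If $p\nmid\qq$, then every $s\Delta_{kj}$ is a $p$-adic unit, so at most one $\alpha_j$ is a non-unit. By \eqref{partial}, $F_p(\alpha)=e_p(G(t))$. The stated formula now follows from $e(G)=\prod_pe_p(G)$, with the following choices. For $p\mid\qq$ and $p\nmid d$, take $\psi_p(t)=F_p(\alpha)e_p(-G(t))$. For $p\mid d$, take $\psi_p(t)=e_p(-G(t))$ if $\alpha\ccc^{-1}$ is prime to $p$, and $\psi_p(t)=0$ otherwise.

It remains to check the period. Which case of these definitions applies depends only on $t\bmod p$. In each non-zero case, $\psi_p(t)$ is $e_p$ of a sum of terms $\kappa_j/\alpha_j(t)$, by \eqref{partial}. Here $\kappa_j$ is independent of $t$, and
$$
\ord_p\kappa_j\geq-\ord_p(ds^3\Ind(\Delta)),\qquad \ord_p\alpha_j(t)\leq\ord_p\Norm\ccc\leq\ord_pd.
$$
Changing $t$ by a multiple of $p^{3\ord_p\qq}$ changes each such term by a $p$-adic integer.
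\end{proof}

All our cancellation will come from one prime factor of $s$. Define
$$
\mathcal{P}(v,\theta)=d\,\Ind(\Delta)^2\sum_{j=1}^4\frac{r_j\theta_j^2}{\prod_{k\neq j}\Delta_{kj}}.
$$
This is an integer-valued polynomial of bounded degree in the eight coordinates of $v$ and $\theta$. With $x_j=v_j/\theta_j$, the sum over $j$ equals $(\Norm\theta)^{-1}\sum_jr_j/\prod_{k\neq j}(x_k-x_j)$. It has a pole along $x_i=x_j$ whenever $r_i\neq r_j$. As $r\notin\QQ$, the polynomial $\mathcal{P}$ is not identically zero.

\begin{lemma}\label{special}
Let $\ell$ be a prime with $\ell\,\|\,s$ and $\ell\nmid d\,\Ind(\Delta)^2\,\Norm\theta\,\mathcal{P}(v,\theta)$. Then $\psi_\ell(t)=0$ if $\ell\mid t$. Moreover, there is an integer $\gamma\not\equiv0\bmod\ell$ such that
$$
\psi_\ell(t+\ell^2u)=\psi_\ell(t)\,e\left(\gamma u\overline{t}^{\,2}/\ell\right)\qquad(\ell\nmid t,\ u\in\ZZ).
$$
\end{lemma}
\begin{proof}
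We have $\alpha_j(t)\equiv t\theta_j\bmod\ell$. If $\ell\mid t$, then no $\alpha_j(t)$ is a unit and $F_\ell=0$. Otherwise they are all units, $\psi_\ell(t)=e_\ell(-G(t))$, and
$$
G(t)-G(t+\ell^2u)\equiv\frac{\ell^2u}{s^3t^2}\cdot\frac{\mathcal{P}(v,\theta)}{d\,\Ind(\Delta)^2}\bmod\ZZ_\ell.\qedhere
$$
\end{proof}

\section{Strategy for the Proof of the Main Theorem}\label{Strategy}
Both theorems are consequences of the following estimate.

\begin{prop}\label{PropF}
There is an absolute constant $\delta_0>0$ with the following property. Let $\Omega\subset K\otimes\RR$ be a fixed bounded set. Suppose that its boundary is covered by finitely many Lipschitz images of $[0,1]^3$ and that the norm does not vanish on its closure. Then, for every datum with $d,|r|\leq H^{\delta_0}$,
$$
\sum_{\alpha\in\ccc\cap H\Omega}F(\alpha)\ll H^{4-\delta_0}.
$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
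We first show that there is an absolute $\delta_1>0$ such that
\begin{equation}\label{typeI}
\sum_{\substack{m\leq x\\ m\equiv a\bmod d}}\ \sum_{\substack{\nu\bmod m\\ f(\nu)\equiv0\bmod m}}e\left(\frac{\overline{d}\,h(\nu)}{m}\right)\ll x^{1-\delta_1}
\end{equation}
whenever $B\mid d$, $\gcd(a,d)=1$, $h\neq0$, and $|h|,d\leq x^{\delta_1}$. It suffices to treat ranges $y/2<m\leq y$ with $y\geq x^{1/2}$. Write the corresponding ideals as $\alpha\ccc^{-1}$, with $\alpha$ in the usual fundamental cone for the units \cite[Chapter VI, \S3]{Lang}, and fix $\ccc$ and the signs of $\alpha$ at the real places. Then $\alpha$ ranges over $y^{1/4}\Omega$ for a fixed set $\Omega$ as in Proposition~\ref{PropF}. The condition $m\equiv a\bmod d$ depends only on $\alpha\bmod d\ccc$. Also $h(\vartheta)\notin\QQ$ and $d^3h(\vartheta)\in\OO$. So \eqref{typeI} follows from \eqref{Fweyl} and Proposition~\ref{PropF}, applied to a datum with modulus $d^4$.

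Now let $|h|,d\leq x^{\delta_1/10}$, with $d$ arbitrary. Write $m=m_0m_1$, where $m_0\mid(Bd)^\infty$ and $\gcd(m_1,Bd)=1$. There are $O(x^\ve)$ possible $m_0\leq x$, and those with $m_0>x^{\delta_1/10}$ contribute $O(x^{1-\delta_1/10+\ve})$. For the others, put $d_1=Bdm_0$ and use
$$
\frac{h(\nu)}{m}\equiv\frac{\overline{m_1}\,h(\nu)}{m_0}+\frac{\overline{d_1}\,Bd\,h(\nu)}{m_1}\bmod1.
$$
We fix $\nu\bmod m_0$ and $m_1\bmod d_1$, and apply \eqref{typeI} to the sum over $m_1$. The theorem follows with $\delta=\delta_1/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{semiprime}]
The terms with $p\leq(\log x)^4$ or $p>x^{\delta_1/10}$ are acceptable by the estimates of Chebyshev and Mertens. In the other terms we may replace the condition $q>p$ by $q\nmid Bp$, at a cost of $O(x^{\delta_1/5})$. Split them into dyadic blocks $\mathcal{B}\subset(P,2P]$ of primes $p$. One block contributes at most
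$$
\sum_{\substack{m\leq x/P\\ \gcd(m,B)=1}}\ \sum_{\nu}\Bigg|\sum_{\substack{p\in\mathcal{B}\\ p\nmid m,\ pm\leq x}}\ \sum_{\nu'}e\left(\frac{\overline{p}\,h(\nu)}{m}+\frac{\overline{m}\,h(\nu')}{p}\right)\Bigg|,
$$
where $\nu$ and $\nu'$ run over the roots modulo $m$ and $p$. Apply Cauchy's inequality in $(m,\nu)$ and expand the square. The terms with $p_1=p_2$ contribute $O(x)$. For $p_1\neq p_2$, split $m$ into classes modulo $d=Bp_1p_2$ and apply \eqref{typeI}, with $B(p_2-p_1)h$ in place of $h$. The square of the contribution of the block is thus $\ll(x/P)(x+P^4x^{1-\delta_1})$. Summing over the blocks gives $O(x/(\log x)^2)$.
\end{proof}

It remains to prove Proposition~\ref{PropF}. We reduce it to three further propositions.

\subsection{Sampling on planes}\label{sampling}
Let $n\in\{3,4\}$. Let $H$, $L$ and $Q$ satisfy
\begin{equation}\label{HLQ}
H^{\eta_0}\leq Q\leq L^{1/50},\qquad L\leq H^{1/20}
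\end{equation}
for some fixed $\eta_0>0$, and put $T=H/L$ and $R=H/Q$. We consider planes $P\subset\ZZ^n$ with $\det P\asymp T^2$. For each of them, fix a reduced basis $(\theta_P,v_P)$ with $|\theta_P|\leq|v_P|$. We call $P$ \emph{regular} if $|v_P|\leq Q^5T$.

Fix a smooth radial function $\chi$ on $\RR^n$, supported in the unit ball and with integral $1$. Let $\chi_n(y)$ be its integral over an affine plane at distance $|y|$ from the origin. For a finitely supported $g:\ZZ^n\to\CC$, define
\begin{equation}\label{model}
\mm_g(P)=\frac{R^{2-n}}{\det P}\sum_{q\leq Q}\ \sideset{}{^*}\sum_{\substack{u\bmod q\\ u\cdot P\subset q\ZZ}}\ \sum_{x\in\ZZ^n}g(x)\,e\left(-\frac{u\cdot x}{q}\right)\chi_n\left(\frac{\operatorname{dist}(x,\RR P)}{R}\right).
\end{equation}
This is the major arc approximation to the sum of $g$ over $P$.

Let $\mathcal{N}$ be a non-empty set of positive integers at most $L/Q^{20}$, none of which has a prime factor at most $Q$. Put $\omega(0)=0$ and
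$$
\omega(s)=\Big(\sum_{k\in\mathcal{N}}\frac1k\Big)^{-1}\#\{k\in\mathcal{N}:k\mid s\}\qquad(s\neq0),
$$
and assume that $\omega(s)\ll H^\ve$ for $|s|\leq H$. For regular $P$, put
$$
S_g(P)=\sum_{s,t\in\ZZ}\omega(s)\,g(sv_P+t\theta_P),
$$
and put $S_g(P)=0$ otherwise.

\begin{prop}\label{PropS}
Suppose that $|g|\leq1$ and that $g$ is supported where $|x|\asymp H$. Then
\begin{align}
\sum_{\det P\asymp T^2}\Big|\sum_{x\in P}g(x)-\mm_g(P)\Big|&\ll T^{2n}L^2Q^{-1/50},\label{S1}\\
\sum_{\det P\asymp T^2}\big|S_g(P)-\mm_g(P)\big|&\ll T^{2n}L^2Q^{-1/50}.\label{S2}
\end{align}
\end{prop}

There are $O(T^{2n})$ planes, and a typical one has about $L^2$ points of size $H$. So these bounds save a power of $Q$.

\subsection{Friable planes}\label{friable}
Given the number $H$ of Proposition~\ref{PropF}, which we may assume to be large, define $Z$, $Y$, $T$ and $L$ by
$$
Y=T^2=Z^{9001},\qquad L=Z^{200},\qquad H=TL.
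$$
Write $E_6$ as a product of fields $E^{(j)}$, where $1\leq j\leq j_0\leq6$. For $1\leq i\leq9000$ and each $j$, consider the degree one primes of $E^{(j)}$ that have a generator $\equiv1\bmod B_1$ and whose norm lies in
$$
\big(2^{6i+j}Z^{[E^{(j)}:\QQ]},\ 2^{6i+j+1}Z^{[E^{(j)}:\QQ]}\big].
$$
These intervals are disjoint. For each such prime, use the unit theorem to choose one generator $\equiv1\bmod B_1$ all of whose conjugates have size $\asymp Z$. Let $\Lambda_i\subset E_6$ be the set of elements whose $j$th component is one of these generators for every $j$. For any choice of $\lambda_i\in\Lambda_i$, the integer $\Norm(\lambda_1\cdots\lambda_{9000})$ is squarefree, and its prime factors satisfy $Z<p\ll Z^6$. By the prime ideal theorem for ray classes,
$$
c_\Lambda=\prod_{i}\sum_{\lambda\in\Lambda_i}|\Norm\lambda|^{-1}\gg Z^{-\ve}.
$$
For $\Delta\in V$ with $|\Delta|\ll Y$ and $\Ind(\Delta)\neq0$, define
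$$
w(\Delta)=c_\Lambda^{-1}\,\#\Big\{(\lambda_i)\in\prod_i\Lambda_i:\ \Delta\in\lambda_1\cdots\lambda_{9000}V\Big\}.
$$
The integer $\Ind(\Delta)^2$ has $O(1)$ prime factors greater than $Z$. Hence $O(1)$ tuples are counted, and $w(\Delta)\ll Z^\ve$.

Let $\mathcal{U}\subset V\otimes\RR$ be a fixed compact set on which $\Ind$ does not vanish. The next proposition says that $w$ behaves like the constant $1$ on the Pl\"ucker quadric.

\begin{prop}\label{PropW}
Let $1\leq X\leq Z^{1/1000}$, and let $\Psi(\Delta)=\Phi_1(\Delta/Y)\varphi_1(\Delta)$. Suppose that $\Phi_1$ is smooth and supported in $\mathcal{U}$, with derivatives of order $j$ bounded by $O_j(X^j)$. Suppose that $|\varphi_1|\leq1$ and that $\varphi_1$ is periodic modulo an integer $q_1\leq X$. Then
$$
\sum_{\Delta\in V,\ \Pf(\Delta)=0}(w(\Delta)-1)\Psi(\Delta)\ll X^{O(1)}Y^4Z^{-1/10000}.
$$
\end{prop}

We will apply Section~\ref{sampling} with $n=4$, with $Q=Z^\eta$ for a small absolute constant $0<\eta\leq1/4000$, and with
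\begin{equation}\label{Nset}
\mathcal{N}=\{p_1\cdots p_{199}:\ p_i\text{ prime},\ 2^iZ<p_i\leq2^{i+1}Z\}.
\end{equation}
All the hypotheses made there are satisfied.

\begin{prop}\label{PropC}
There is an absolute constant $\kappa>0$ with the following property. Take a datum with $d,|r|\leq Z^{1/2}$, and let $g$ be the restriction of $F$ to a cube contained in $H\Omega$. Let $\Delta\in\mathcal{Q}\cap Y\mathcal{U}$ and $P=P_\Delta$. If $w(\Delta)\neq0$ and $\mathcal{P}(v_P,\theta_P)\neq0$, then
$$
S_g(P)\ll L^2Z^{-\kappa}.
$$
\end{prop}

\subsection{Proof of Proposition~\ref{PropF}}
For a smooth compactly supported function $\Phi\geq0$ on $V\otimes\RR$ and a non-zero $\alpha\in\RR^4$, put
$$
J(\alpha)=\frac{1}{\zeta(3)|\alpha|^2}\int_{\alpha\wedge\RR^4}\Phi.
$$
If $\Norm\alpha\neq0$, then $\Ind$ does not vanish identically on the $3$-space $\alpha\wedge\RR^4$. By compactness, we can therefore choose $\Phi$ so that $\Ind$ does not vanish on its support $\mathcal{U}$ and so that $J\gg1$ on $\Omega$. The function $J$ is smooth.

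Let $\alpha\in\ccc\cap H\Omega$ be primitive. The $\Delta\in\mathcal{Q}$ with $\alpha\in P_\Delta$ are the primitive vectors of the lattice $\alpha\wedge\ccc$. This lattice has rank $3$ and covolume $|\alpha|^2$, and it is spanned by vectors of length $O(H)$. We detect primitivity by $\sum_{k\mid\Delta}\mu(k)$, and use Poisson summation for $k\leq H^{1/4}$. Since $Y\geq H^{19/10}$, the larger $k$ contribute $\ll Y^3H^{-5/2}+YH\ll Y^3H^{-5/2}$. Thus
$$
\sum_{\Delta\in\mathcal{Q},\ \alpha\in P_\Delta}\Phi(\Delta/Y)=Y^3H^{-2}\big(J(\alpha/H)+O(H^{-1/2})\big).
$$
Let $g$ be the restriction of $F$ to a cube in $H\Omega$. As $g$ is supported on primitive vectors, the last formula and \eqref{S1} give
\begin{equation}\label{step1}
Y^3H^{-2}\sum_\alpha g(\alpha)J(\alpha/H)=\sum_{\Delta\in\mathcal{Q}}\Phi(\Delta/Y)\,\mm_g(P_\Delta)+O(T^8L^2Q^{-1/50}).
\end{equation}
Note that $Y^3H^2=Y^4L^2=T^8L^2$.

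We next insert the weight $w$. In \eqref{model}, the condition $u\cdot P_\Delta\subset q\ZZ$ says that the contraction of $\Delta$ with $u$ vanishes modulo $q$. Also $\det P_\Delta=|\Delta|$ and $\operatorname{dist}(x,\RR P_\Delta)=|x\wedge\Delta|/|\Delta|$. Hence $\Phi(\Delta/Y)\mm_g(P_\Delta)$ is a linear combination of functions $\Psi(\Delta)$ as in Proposition~\ref{PropW}, with $X=Q$. The absolute values of the coefficients have sum $\ll Q^5H^4R^{-2}Y^{-1}=Q^7L^2$.

Again we detect primitivity by $\sum_{k\mid\Delta}\mu(k)$. By the divisor bound, $\Pf$ has $O(N^{4+\ve})$ integer zeros of size at most $N$. So for each $\Psi$, the terms with $k>Q^3$ contribute $O(Y^{4+\ve}Q^{-9})$. To the other terms we apply Proposition~\ref{PropW} with $X=Q^4$. If $\eta$ is small enough, we obtain
\begin{equation}\label{step2}
\sum_{\Delta\in\mathcal{Q}}(w(\Delta)-1)\Phi(\Delta/Y)\,\mm_g(P_\Delta)\ll T^8L^2Q^{-1}.
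\end{equation}

By \eqref{step1}, \eqref{step2} and \eqref{S2}, the left side of \eqref{step1} equals
$$
\sum_{\Delta\in\mathcal{Q}}w(\Delta)\Phi(\Delta/Y)\,S_g(P_\Delta)+O(T^8L^2Q^{-1/60}).
$$
The bases of the regular planes lie in $O(\log Q)$ boxes of volume $\asymp T^8$ whose sides are $\gg T/Q^5$. A non-zero polynomial of bounded degree vanishes at a proportion $O(Q^5/T)$ of the integer points of such a box. So the planes with $\mathcal{P}(v_P,\theta_P)=0$ contribute $O(T^7L^2Q^6)$. Proposition~\ref{PropC} applies to the rest. We conclude that, for an absolute $\delta_2>0$,
$$
\sum_\alpha g(\alpha)J(\alpha/H)\ll H^{4-\delta_2}.
$$
Finally, cut $H\Omega$ into cubes of side $H^{1-\delta_2/5}$. The cubes that meet the boundary contain $O(H^{4-\delta_2/5})$ points. On each of the other $O(H^{4\delta_2/5})$ cubes, $J(\alpha/H)$ is $\gg1$ and is constant up to $O(H^{-\delta_2/5})$. Summing over the cubes proves Proposition~\ref{PropF}.\qed

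\section{Preliminaries from Fourier Analysis}
For a finitely supported $\gamma:\ZZ^n\to\CC$, write $\widehat\gamma(\xi)=\sum_y\gamma(y)e(-\xi\cdot y)$ and $\|\gamma\|^2=\sum_y|\gamma(y)|^2$. We use the large sieve in the following form \cite{Hux}. If $\gamma$ is supported where $|y|\ll N$, and the points $\xi_i\in\RR^n/\ZZ^n$ are at least $1/N$ apart, then
\begin{equation}\label{ls}
\sum_i|\widehat\gamma(\xi_i)|^2\ll N^n\|\gamma\|^2.
\end{equation}

\begin{lemma}\label{poisson}
Let $\mathcal{L}\subset\ZZ^n$ be a sublattice of index $N$, spanned by vectors of length at most $A_1$. Let $\varphi_1$ be bounded and periodic modulo an integer $q$ prime to $N$. Let $\Phi_1$ be smooth and supported in a ball of radius $H^{O(1)}$, with derivatives of order $j$ bounded by $O_j(A_2^{-j})$. If $A_2\geq qA_1H^{\eta_1}$ for a fixed $\eta_1>0$, then, up to a negligible error,
$$
\sum_{x\in\mathcal{L}}\varphi_1(x)\Phi_1(x)=\frac1N\Big(\EE_{x\bmod q}\,\varphi_1(x)\Big)\int_{\RR^n}\Phi_1.
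$$
\end{lemma}
\begin{proof}
Each class modulo $q$ meets $\mathcal{L}$ in one coset of $q\mathcal{L}$. Apply Poisson summation to each coset. The non-zero dual vectors have length at least $1/(qA_1)$, so repeated integration by parts shows that their contribution is negligible.
\end{proof}

In the notation of Section~\ref{sampling}, define
$$
\kk(x)=R^{-n}\chi(x/R)\sum_{q\leq Q}C_q(x),\qquad C_q(x)=\sideset{}{^*}\sum_{u\bmod q}e\left(\frac{u\cdot x}{q}\right),
$$
and put $g^\sharp=g*\kk$ and $g^\flat=g-g^\sharp$. If $g$ is as in Proposition~\ref{PropS}, then both functions are $O(Q^5)$ and are supported where $|x|\asymp H$. By Poisson summation, $\widehat\kk(\xi)$ is the sum of $\widehat\chi(R(\xi-\xi_0))$ over all $\xi_0\in\QQ^n$ with denominator at most $Q$. So, up to a negligible error,
\begin{equation}\label{khat}
\widehat\kk(u/q+z)=1+O(R|z|)\qquad(q\leq Q,\ |z|\leq Q^{-3}).
\end{equation}

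\begin{lemma}\label{content}
Let $g$ be as in Proposition~\ref{PropS}. For every positive integer $c\leq Q^6$,
$$
\sum_{y\in\ZZ^n}|g^\flat(cy)|^2\ll H^\ve(H/c)^n.
$$
\end{lemma}
\begin{proof}
It suffices to prove this for $g^\sharp$. For $a\in\ZZ^n$, put $\kk_a(y)=\kk(cy-a)$. Then $y\mapsto g^\sharp(cy)$ is the sum, over representatives $a$ modulo $c$, of the convolutions of $y\mapsto g(cy+a)$ with $\kk_a$. By Plancherel's theorem, it is enough to show that $\sum_a\sup|\widehat{\kk_a}|\ll H^\ve$.

We have $|C_q(x)|\leq\sum_{k\mid q,\,k\mid x}k^n$. So the mean of $|C_q(cy-a)|$ over $y$ is at most $\tau(q)D(a)$, where $\tau$ is the divisor function and $D(a)=\sum_{k\mid c,\,k\mid a}k^n$. All the frequencies of $y\mapsto C_q(cy-a)$ have exact denominator $q/\gcd(q,c)$, and a given denominator arises from at most $\tau(c)$ values of $q$. Hence every Fourier coefficient of the periodic function $\sum_{q\leq Q}C_q(cy-a)$ is $\ll H^\ve D(a)$. Its frequencies are at least $Q^{-2}$ apart. The Fourier transform of $y\mapsto R^{-n}\chi((cy-a)/R)$ on $\RR^n$ is $\ll c^{-n}(1+R|\xi|/c)^{-n-1}$, and $R/c\geq Q^2$. Therefore $\sup|\widehat{\kk_a}|\ll H^\ve c^{-n}D(a)$. Finally, $\sum_{a\bmod c}D(a)=c^n\tau(c)$.
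\end{proof}

The last lemma is the classical circle method for the form $\Pf$. For $\sigma>0$ and $N\in\ZZ$, put
$$
\delta_{Q,\sigma}(N)=\frac1\sigma\chi_3\left(\frac N\sigma\right)\sum_{q\leq Q}\ \sideset{}{^*}\sum_{j\bmod q}e\left(-\frac{jN}{q}\right),
$$
and note that $\int_\RR\chi_3=1$.

\begin{lemma}\label{circle}
Let $\Psi$ be as in Proposition~\ref{PropW}, let $1\leq Q\leq Z$, and let $\sigma\asymp Y^2/Q$. Then
$$
\sum_{\Delta\in V}\Psi(\Delta)\,\delta_{Q,\sigma}(c_0\Pf(\Delta))=\sum_{\Pf(\Delta)=0}\Psi(\Delta)+O(X^{O(1)}Y^{4+\ve}Q^{-1}).
$$
\end{lemma}
\begin{proof}
Put $S(\xi)=\sum_\Delta\Psi(\Delta)e(\xi c_0\Pf(\Delta))$. The difference of the two sums is $\int_0^1S(\xi)(\widehat{\delta_{Q,\sigma}}(\xi)-1)\,d\xi$. Write $\xi=j/q+z$ with $\gcd(j,q)=1$, $q\leq Y$ and $|z|\leq1/(qY)$. As in \eqref{khat}, we have $\widehat{\delta_{Q,\sigma}}(\xi)-1\ll1$ always, and $\widehat{\delta_{Q,\sigma}}(\xi)-1\ll\sigma|z|$ up to a negligible error if $q\leq Q$.

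Expand $\Psi$ into additive characters, at a cost of $X^{O(1)}$. Since $\Pf$ is a sum of three products of two variables, $S(\xi)$ then factors into three double sums. Each is bounded by a sum of the form
$$
\sum_{|u|\ll Y}\min\left(Y,\|\xi u+\beta\|^{-1}\right)\ll\frac{Y^{2+\ve}}{q(1+Y^2|z|)}.
$$
Here we used the standard bound $\ll(Y/q'+1)(Y+q'\log q')$, valid whenever $|\xi-j'/q'|\leq q'^{-2}$ and $\gcd(j',q')=1$. One takes $q'=q$ if $|z|\leq Y^{-2}$, and otherwise a Dirichlet approximation with $q'\asymp1/(q|z|)$. The integral is therefore
$$
\ll X^{O(1)}Y^{4+\ve}\Big(\sum_{q>Q}q^{-2}+\frac1Q\sum_{q\leq Q}q^{-2}\int_\RR\frac{|y|\,dy}{(1+|y|)^3}\Big).\qedhere
$$
\end{proof}

\section{Proof of Proposition~\ref{PropS}}
\subsection{The structured part}
Sort the planes by a power of two $W\geq1$ with $|v_P|\asymp TW$ and $|\theta_P|\asymp T/W$. Since $|v_P\cdot\theta_P|\leq|\theta_P|^2/2$, the number of planes with a given $W$ is
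$$
\ll(T/W)^n(TW)^{n-1}(T/W)=T^{2n}W^{-2}.
$$
Each of them has $O(L^2+LW)$ points of size $O(H)$, and trivially $\mm_g(P)\ll Q^5L^2$. So the irregular planes contribute $O(T^{2n}L^2Q^{-5})$ to \eqref{S1} and to \eqref{S2}. For a regular plane, the points with $s=0$ number $O(LQ^5)$. Hence \eqref{S1} follows from \eqref{S2} with $\mathcal{N}=\{1\}$, and it suffices to prove \eqref{S2} for regular planes.

Let $P$ be regular. The function $(s,t)\mapsto\chi((sv_P+t\theta_P-x)/R)$ is smooth at scale $L/Q^6$. For $k\in\mathcal{N}$, apply Lemma~\ref{poisson} to the lattice of pairs $(s,t)$ with $k\mid s$. This gives, up to a negligible error,
$$
\sum_{k\mid s}\sum_tg^\sharp(sv_P+t\theta_P)=\frac{\mm_g(P)}{k}.
$$
Sum over $k$, divide by $\sum_{k\in\mathcal N} 1/k$, and remove the terms with $s=0$. These have weight at most $L/Q^{20}$, so they contribute $O(L^2Q^{-10})$. Hence $S_{g^\sharp}(P)=\mm_g(P)+O(L^2Q^{-10})$, and it remains to bound $\sum_P|S_{g^\flat}(P)|$.

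\subsection{The variance of the remainder}
Fix $W\ll Q^5$, and split $S_{g^\flat}(P)$ according to $c=\gcd(s,t)$. There are $O(L^2Q^{-6})$ relevant pairs with $s\neq0$ and $c>Q^6$. They contribute $O(H^\ve L^2Q^{-1})$ for each plane, which is acceptable.

Now fix $c\leq Q^6$, and put
$$
\gamma(y)=g^\flat(cy),\qquad H'=H/c,\qquad L'=L/c,\qquad U=Q^{1/20}.
$$
As the bases are reduced, $\gamma(sv_P+t\theta_P)$ vanishes unless $\max(W|s|,|t|/W)\asymp L'$. Let $\mathcal{S}$ be the set of coprime pairs $(s,t)$ in this range, so that $\#\mathcal{S}\ll L'^2$. Let $\Xi\geq0$ be a fixed smooth compactly supported function on $\RR^n$ that is at least $1$ on a large ball. Consider
$$
\mathcal{V}=\sum_{v,\theta\in\ZZ^n}\Xi\left(\frac{v}{TW}\right)\Xi\left(\frac{W\theta}{T}\right)\Big|\sum_{(s,t)\in\mathcal{S}}\omega(cs)\gamma(sv+t\theta)\Big|^2.
$$
We claim that
\begin{equation}\label{variance}
\mathcal{V}\ll H^\ve T^{2n}L'^4\cdot
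\begin{cases}
U^{-1}&\text{if }c\leq U,\\
1&\text{if }U<c\leq Q^6.
\end{cases}
\end{equation}
Granting this, apply Cauchy's inequality over the $O(T^{2n})$ planes, and then sum over $c$ and $W$. We get $\sum_P|S_{g^\flat}(P)|\ll H^\ve T^{2n}L^2U^{-1/2}$, which proves the proposition.

To prove \eqref{variance}, expand the square. For $(s,t),(s',t')\in\mathcal{S}$, put $D=st'-s't\ll L'^2$ and
$$
I=\sum_{v,\theta}\Xi\left(\frac{v}{TW}\right)\Xi\left(\frac{W\theta}{T}\right)\gamma(sv+t\theta)\,\overline{\gamma(s'v+t'\theta)}.
$$
Given $(s,t)$ and $D$, there are $O(1)$ choices of $(s',t')$. Two pairs $(v,\theta)$ with the same value of $sv+t\theta$ differ by $(tz,-sz)$ with $z\in\ZZ^n$ and $|z|\ll T/L'$. So Cauchy's inequality and Lemma~\ref{content} give
$$
I\ll(T/L')^n\|\gamma\|^2\ll H^\ve T^{2n}.
$$
This proves the second case of \eqref{variance}. It also shows that the terms with $|D|\leq L'^2/U$ are acceptable in the first case.

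Suppose that $c\leq U$ and $|D|>L'^2/U$. Put $y=sv+t\theta$ and $y'=s'v+t'\theta$. Since both pairs are coprime, $(y,y')$ runs once over the lattice $y'\equiv by\bmod D$, for some $b$ prime to $D$. We have $Dv=t'y-ty'$ and $D\theta=sy'-s'y$. So the arguments of $\Xi$ are linear in $(y,y')$, with coefficients $\ll L'/(|D|T)\ll U/H'$. Detect the congruence by additive characters, and apply Fourier inversion to both factors $\Xi$. The frequencies of $\Xi$ that exceed $U$ are negligible. By Cauchy's inequality, up to a negligible error,
$$
I\ll|D|^{-n}\sum_{u\bmod D}M(u/D)^2,\qquad\text{where}\quad M(\xi)=\sup_{|z|\ll U^2/H'}|\widehat\gamma(\xi+z)|.
$$
Now sum over $(s,t)$ and $D$, and write $u/D$ in lowest terms. The contribution to $\mathcal{V}$ is
\begin{equation}\label{fractions}
\ll H^\ve U^nL'^{4-2n}\sum_{q\ll L'^2}\frac1q\ \sideset{}{^*}\sum_{u\bmod q}M(u/q)^2.
\end{equation}
Distinct points $u/q$ are $\gg L^{-4}$ apart, and $U^2/H'\leq L^{-5}$. By \eqref{ls} and Lemma~\ref{content}, the part of the double sum with $q>Q^{1/4}$ is $\ll H^\ve H'^{2n}Q^{-1/4}$. For $q\leq Q^{1/4}$, we use
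$$
\widehat\gamma(\xi)=c^{-n}\sum_{j\bmod c}\Big((1-\widehat\kk)\,\widehat g\Big)\left(\frac{\xi+j}{c}\right).
$$
As $cq\leq Q$, \eqref{khat} gives $M(u/q)\ll H^nU^2/Q\leq H'^nU^6/Q$. So these $q$ contribute $\ll H'^{2n}U^{12}/Q\ll H'^{2n}Q^{-1/4}$. Since $H'=TL'$ and $U^4Q^{-1/4}=U^{-1}$, the expression \eqref{fractions} is $\ll H^\ve T^{2n}L'^4U^{-1}$. This proves \eqref{variance}.\qed

\section{Proof of Proposition~\ref{PropW}}
\subsection{A bilinear form}
For $\lambda_i\in\Lambda_i$, put $\lambda=\lambda_1\cdots\lambda_{6000}$. For $\Theta\in V$, let $\beta(\Theta)$ be the number of tuples $(\lambda_{6001},\dots,\lambda_{9000})$ with $\Theta\in\lambda_{6001}\cdots\lambda_{9000}V$. By \eqref{dot},
\begin{equation}\label{bilinear}
c_\Lambda\sum_{\Pf(\Delta)=0}w(\Delta)\Psi(\Delta)=\sum_{\lambda_1,\dots,\lambda_{6000}}\ \sum_{\substack{\Theta\in V\\ \ba(\lambda)\cdot\bb(\Theta)=0}}\beta(\Theta)\Psi(\lambda\Theta).
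\end{equation}
In every non-zero term, $|\lambda_{ij}|\asymp Z^{6000}$ and $|\Theta_{ij}|\asymp Z^{3001}$ for all $i\neq j$. Hence
$$
|\ba(\lambda)|\asymp Z^{12000},\qquad|\bb(\Theta)|\asymp Z^{6002},\qquad\beta(\Theta)\ll1.
$$
The vector $\ba(\lambda)$ is primitive, so the plane $\ba(\lambda)^\perp\subset\ZZ^3$ has determinant $|\ba(\lambda)|$. This plane determines $|\Norm\lambda|$, and so it arises from $O(1)$ tuples.

We separate the variables in $\Psi(\lambda\Theta)$. Fixing $\lambda$ modulo $q_1B_1$ makes $\varphi_1(\lambda\Theta)$ a function of $\Theta$ alone. After inserting fixed smooth cut-offs to the ranges above, we apply Fourier inversion to $\Phi_1(\lambda\Theta/Y)$ in the twelve variables $(\lambda/Z^{6000},\Theta/Z^{3001})$. This writes $\Psi(\lambda\Theta)$ as a superposition, of total mass $X^{O(1)}$, of products $\Psi'(\lambda)\Psi''(\Theta)$. Here $|\Psi'|,|\Psi''|\leq1$, and $\Psi''$ is supported where $|\Theta_{ij}|\asymp Z^{3001}$. For each product, put
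$$
g(b)=\sum_{\bb(\Theta)=b}\beta(\Theta)\Psi''(\Theta)\qquad(b\in\ZZ^3).
$$
By \eqref{fibres}, $g\ll Z^\ve$. We apply \eqref{S1} to $g$, with $n=3$ and with $(H,L,Q)$ replaced by $(Z^{6002},Z^2,Q')$, where $Q'=Z^{1/100}$. Conditions \eqref{HLQ} hold, and the parameter $T$ becomes $Z^{6000}$. So we may replace the sum of $g$ over $\ba(\lambda)^\perp$ by $\mm_g(\ba(\lambda)^\perp)$ for all $\lambda$, with a total error
\begin{equation}\label{bilerror}
\ll X^{O(1)}Z^{36004+\ve}Q'^{-1/50}=X^{O(1)}Y^4Z^{-1/5000+\ve}.
\end{equation}

\subsection{The main term}
Let $\ba=\ba(\lambda)$. The vectors $u$ in \eqref{model} are the $j\ba$ with $\gcd(j,q)=1$, and the distance from $b$ to the real plane orthogonal to $\ba$ is $|\ba\cdot b|/|\ba|$. Hence
$$
\mm_g(\ba^\perp)=\sum_bg(b)\,\delta_{Q',\sigma}(\ba\cdot b),\qquad\sigma=\sigma(\lambda)=\frac{Z^{6002}|\ba|}{Q'}\asymp\frac{Y^2}{Q'}.
$$
This is linear in $g$, so we can undo the separation of variables. Up to the error \eqref{bilerror}, the sum \eqref{bilinear} equals
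$$
\sum_{\lambda_1,\dots,\lambda_{9000}}\ \sum_{\Delta\in\lambda_1\cdots\lambda_{9000}V}\Psi(\Delta)\,\delta_{Q',\sigma(\lambda)}(c_0\Pf(\Delta)).
$$
The lattice in the inner sum is spanned by vectors of length $O(Y/Z)$, and its index $|\Norm(\lambda_1\cdots\lambda_{9000})|$ has no prime factor at most $Z$. The summand is a sum of products of a function of period at most $XQ'$ and a function that is smooth at scale $Y/Q'$. By Lemma~\ref{poisson}, applied to this lattice and to $V$, the inner sum equals the sum over all of $V$ divided by the index, up to a negligible error. Lemma~\ref{circle} evaluates the sum over $V$. The reciprocals of the indices add up to $c_\Lambda$. Dividing by $c_\Lambda\gg Z^{-\ve}$ completes the proof.\qed

\section{Proof of Proposition~\ref{PropC}}
We may assume that $P$ is regular. Write $v=v_P$ and $\theta=\theta_P$, with $|v|\asymp TW$ and $W\ll Q^5\leq Z^{1/10}$. If $g(sv+t\theta)\neq0$, then $|s|\ll L/W$. For each $s$, the integers $t$ for which $sv+t\theta$ lies in the cube form an interval $\mathcal{I}$ of length $O(LW)$.

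By \eqref{Nset}, we must sum over representations $s=p_1\cdots p_{199}s_0$ with $0<|s_0|\ll Z/W$. There are $O(L/W)$ of them, each with weight $O(Z^\ve)$. Put $\ell=p_1$. The integer $d\,\Ind(\Delta)^2\,\Norm\theta\,\mathcal{P}(v,\theta)$ is non-zero and has size $Z^{O(1)}$, so it has $O(1)$ prime factors greater than $Z$. Also, $O(1)$ values of $s_0$ are divisible by a given $\ell$. So the hypothesis of Lemma~\ref{special} fails for $O(Z^{199})$ representations, and these contribute $O(L^2Z^{-1/2})$. For the others, it suffices to prove that
\begin{equation}\label{linebound}
\sum_{t\in\mathcal{I}}F(sv+t\theta)\ll LWZ^{-2\kappa}.
\end{equation}

We apply Lemma~\ref{line}. For $t\in\mathcal{I}$ we have $|\alpha_j(t)|\asymp H$, and $|\Delta_{kj}|\asymp Y$. So $G(t)\ll Z^{1/2}T^3H^{-1}Y^{-3}$, and we may replace $e(G(t))$ by $1$. Since $w(\Delta)\neq0$, we can write $\Delta=\lambda_1\cdots\lambda_{9000}\Delta_0$ with $\Delta_0\in V$ and $|\Delta_0|\ll Z$. Thus
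$$
\qq=d\,|s_0|\,p_1\cdots p_{199}\,\Norm(\lambda_1\cdots\lambda_{9000})^2\,\Ind(\Delta_0)^2.
$$
The norm is squarefree with prime factors $O(Z^6)$, and $\Ind(\Delta_0)^2\ll Z^{12}$. So every prime power dividing $\qq$ is $O(Z^{27})$. The periods of the $\psi_p$ are therefore at most $Z^{82}$, and their product is $Z^{O(1)}$. Grouping them greedily, we can write
$$
a(t):=\varphi(\alpha(t))\prod_{p\mid\qq}\psi_p(t)=\psi_\ell(t)\prod_{i=1}^ka_i(t).
$$
Here $k$ is bounded by an absolute constant, $|a_i|\leq1$, and $a_i$ has a period $q_i\leq Z^{82}$ that is prime to $\ell$. The function $\psi_\ell$ has period $\ell^3$.

Let $y_1,\dots,y_k$ range over the integers in $[1,Z^{1/2}]$, and put
$$
A(t_0)=\EE_{t_0<t\leq t_0+\ell^3}\ \EE_{y_1,\dots,y_k}\ a(t+q_1y_1+\dots+q_ky_k).
$$
Then $\sum_{t\in\mathcal{I}}a(t)=\sum_{t_0\in\mathcal{I}}A(t_0)+O(Z^{83})$. The factor $a_i(t+\sum_jq_jy_j)$ does not depend on $y_i$. Applying Cauchy's inequality once for each $i$ removes all these factors, and gives
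$$
|A(t_0)|^{2^k}\leq\EE_{y,y'}\Big|\EE_{t\bmod\ell^3}\prod_{\epsilon\in\{0,1\}^k}\mathcal{C}^{|\epsilon|}\psi_\ell(t+\epsilon\cdot b)\Big|,\qquad b_i=q_i(y_i'-y_i),
$$
where $\mathcal{C}$ is complex conjugation and $|\epsilon|=\sum_i\epsilon_i$.

The terms with $y_i=y_i'$ for some $i$ contribute $O(Z^{-1/2})$. In the other terms, no $b_i$ is divisible by $\ell$. Replace $t$ by $t+\ell^2u$ and average over $u\bmod\ell$. By Lemma~\ref{special}, the result is zero unless all the $t+\epsilon\cdot b$ are prime to $\ell$ and
\begin{equation}\label{rational}
\sum_{\epsilon\in\{0,1\}^k}\frac{(-1)^{|\epsilon|}}{(t+\epsilon\cdot b)^2}\equiv0\bmod\ell.
\end{equation}
In $\FF_\ell[X]/(X^\ell-1)=\FF_\ell[X]/(X-1)^\ell$, each $1-X^{b_i}$ is a unit times $1-X$. As $k<\ell$, the product $\prod_i(1-X^{b_i})=\sum_\epsilon(-1)^{|\epsilon|}X^{\epsilon\cdot b}$ is non-zero in this ring. Hence the poles in \eqref{rational} do not all cancel. The left side is thus a non-zero rational function over $\FF_\ell$, with at most $2^{k+1}$ zeros, and the average over $t$ is $O(1/\ell)$.

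We conclude that $A(t_0)\ll Z^{-2^{-k-1}}$. As $L=Z^{200}$, this proves \eqref{linebound}. This completes the proof of Proposition~\ref{PropC}, and with it the proofs of Theorems~\ref{mainthm} and~\ref{semiprime}.\qed

\appendix
\section{Heuristics}\label{limits}
This appendix explains where the method stops. Nothing in it is used above, and it claims no theorem.

Lemmas~\ref{line} and~\ref{special} and Proposition~\ref{PropS} have evident analogues in every degree $n$. The obstacle is Proposition~\ref{PropW}. There are about $Y^n$ planes of height $Y$ in $\ZZ^n$, and the index form has size $Y^{n(n-1)/2}$. A bilinear argument for $\Delta=\lambda\Theta$ needs a typical value of each factor to occur in many planes. So the index must split into two factors, each smaller than $Y^n$. This is possible only if $n(n-1)/2<2n$, that is, $n\leq4$. Degree $5$ lies exactly on the boundary.

For prime moduli, one would need bilinear estimates for $\rho_h(m_1m_2)$ in which both variables are large. The proof of Theorem~\ref{semiprime} allows only $m_1\leq x^{\delta_1/10}$. Indeed, $m_1$ becomes part of the period of $F$ along a line, and its prime factors must be much smaller than the length of the line.

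\end{document}
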